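# Semi-algebraic sets: mod 2 homology is singly exponential, triangulation is doubly exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes all mod 2 Betti numbers of an arbitrary semi-algebraic set in singly exponential time. For a set defined by a system of $s$ equations and inequalities of degree $d$ in $n$ variables, the time is $(sd)^{O(n)}$. This bound is new even for counting the connected components of a real algebraic set. We also show that compact real algebraic sets defined by $O(n)$ quadrics can require triangulations of doubly exponential size, and that a one-parameter family of such sets can contain doubly exponentially many homeomorphism types. This disproves a conjecture of Basu and Vorobjov.

## 1. Introduction

Let $S\subset\mathbb R^n$ be defined by $s$ polynomials of degree at most $d\ge2$. Its Betti numbers are at most $(sd)^{O(n)}$. The general way to compute them is to triangulate $S$ by cylindrical decomposition, which costs $(sd)^{2^{O(n)}}$ [BPR]. This gap raises three well-known questions.

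1. Can all Betti numbers be computed in singly exponential time? Kettner [K, §1.2] calls this "a very important open problem".
2. Is the number of homeomorphism types among the fibres of a semi-algebraic map singly exponential? This is conjectured in [BV, §1] and [K, §1.3].
3. Can triangulations be computed in singly exponential time? Basu and Karisani [BK] call this a "holy grail" of the subject.

**Previous results.** The roadmap method, introduced by Canny [C], computes $b_0$ in $s^{n+1}d^{O(n^2)}$ operations [BPR]. For algebraic sets, Basu and Roy [BR] obtained a bound polynomial in $n^{n\log^3n}d^{n\log^2n}$. Safey El Din and Schost [SS] gave a probabilistic $(nd)^{O(n\log n)}$ algorithm in the smooth bounded case. The bound $d^{O(n)}$ had not been reached.

Basu [B] computed $b_0,\dots,b_\ell$ in $(sd)^{n^{O(\ell)}}$ operations, and [BK] extends this to any coefficients. This is singly exponential only for fixed $\ell$. The numerical algorithms of [BCL, BCT] compute all homology groups, but their cost depends on a condition number, and is singly exponential only outside an exceptional set of inputs. To my knowledge, no worst-case bound better than doubly exponential was known for all Betti numbers over any field.

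On Question 2, singly exponential bounds are known for homotopy types [BV]. Sharper bounds hold for stable homotopy types of sets defined by few quadrics [K].

**New results.** We answer Question 1 positively for coefficients in $\mathbb F_2$, and Questions 2 and 3 negatively.

**Theorem A.** *Let $P_1,\dots,P_s\in\mathbb Z[x_1,\dots,x_n]$ have degree at most $d\ge2$ and coefficients of bit size at most $\tau$. All the numbers $\dim H_i(S;\mathbb F_2)$ can be computed deterministically*

*(a) in $\tau^{O(1)}(sd)^{O(n)}$ bit operations, if $S$ is defined by a conjunction of conditions $P_i=0$, $P_i\ge0$, $P_i>0$;*

*(b) in $(L\tau)^{O(1)}(sd)^{O(n^2)}$ bit operations, if $S$ is defined by any Boolean formula of length $L$ in such conditions.*

There is no smoothness, compactness or genericity assumption. In particular, the connected components of a real algebraic set can be counted in time $d^{O(n)}$, up to a factor polynomial in the input length. This matches the Oleinik–Petrovskii–Thom–Milnor bound up to the constant in the exponent.

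The proof needs characteristic 2. It gives the rational Betti numbers when $H_*(S;\mathbb Z)$ has no 2-torsion, but I do not solve Question 1 over $\mathbb Q$ in general.

**Theorem B.** *For every $n\ge1$ there is a system of $O(n)$ equations of degree at most two, with integer coefficients, in $O(n)$ variables and one parameter $a$, whose real solution sets $X_a$ are compact and satisfy the following.*

*(a) The sets $X_a$, $-1\le a\le1$, have more than $2^{2^n}$ homeomorphism types.*

*(b) Every simplicial complex homeomorphic to $X_{-1}$ has at least $2^{2^n}$ vertices. Every Whitney stratification of $X_{-1}$ with connected strata has at least $2^{2^n}$ strata.*

The homeomorphisms need not be semi-algebraic. By summing squares one can use a single quartic equation. So the doubly exponential bounds from cylindrical decomposition are sharp for these problems, up to the constant in the top exponent.

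**Method and credit.** For Theorem A we reduce to a sublevel set of one polynomial $f$. We compute $H^n(\mathbb C^n,f^{-1}(t);\mathbb F_2)$ and its monodromy by slicing, one variable at a time. Each step needs only one plane curve, obtained directly from $f$ after substituting small integers for some variables. Only matrices over $\mathbb F_2$ are passed back from one step to the next, so degrees do not accumulate. The complex cohomology lies in a single degree, so Smith theory gives an exact formula for the real locus in place of the usual inequality.

Slicing goes back to Lefschetz. Its sheaf form is in the spirit of Nori [N], and the braid action on $H^1$ is as in Dettweiler–Wewers [DW]. Lefschetz pencils were used to compute the homology of complex hypersurfaces in [LPV]. Studying real loci through conjugation and monodromy is classical; see for example [MP]. Theorem B uses the doubling formula of Davenport and Heintz [DH], together with the observation that topological closure can simulate a quantifier.

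**Conventions.** All (co)homology and Betti numbers have coefficients in $k=\mathbb F_2$. Time means bit operations. In a *bounded* number of real variables, cylindrical decomposition, quantifier elimination and comparison of algebraic numbers take time polynomial in the number, degrees and bit size of the polynomials [BPR, Chs. 11, 14]. We use this freely. In particular, a semi-algebraic space curve can be cut into points and arcs, with their adjacencies, in polynomial time.

## 2. The cohomology sheaf of a family

Fix $D\ge2$. An *admissible family* in $m\ge0$ variables, with parameters $\theta\in\mathbb C^r$, is a polynomial
$$g(\theta,z)=c_1z_1^D+\dots+c_mz_m^D+h(\theta,z),\qquad c_i\in\mathbb C^*,\quad \deg_z h<D.$$
For $r=0$ we speak of an admissible polynomial. Put $Z_\theta=\{z:g(\theta,z)=0\}$ and $\mu=(D-1)^m$.

The derivatives $\partial_ig=\partial g/\partial z_i$ have leading terms $Dc_iz_i^{D-1}$. Hence the Jacobian algebra $\mathbb C[\theta,z]/(\partial_1g,\dots,\partial_mg)$ is free over $\mathbb C[\theta]$, with basis $z^\alpha$, $0\le\alpha_i\le D-2$. Let $\Delta_g(\theta)$ be the determinant of multiplication by $g$ on this algebra. It is the product of the values of $g(\theta,\cdot)$ at its $\mu$ critical points, counted with multiplicity. For $m=0$ the point $\mathbb C^0$ counts as critical, and $\Delta_g=g$.

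If $g$ has one parameter $u$ and $m\ge1$, write $w=z_1$. Let $g'$ be the same polynomial, regarded as an admissible family in $z_2,\dots,z_m$ with parameters $(u,w)$.

**Lemma 1.** *(a) Suppose $r\le2$ and $g$ has total degree at most $D$ and integer coefficients of bit size $\tau$. Then $\deg\Delta_g\le D\mu$, and $\Delta_g$ can be computed in time $(\tau D^{m+1})^{O(1)}$.*

*(b) The leading coefficient of $\Delta_{g'}(u,w)$ in $w$ is a nonzero constant.*

*Proof.* (a) Rewriting $z_i^{D-1}$ as $-\partial_ih/(Dc_i)$ lowers the degree in $z$ and does not raise the total degree. So the $(\beta,\alpha)$ entry of the multiplication matrix has degree at most $D+|\alpha|-|\beta|$. This gives the degree bound.

To compute the matrix, reduce the $D^{O(m+1)}$ monomials in $z$ of degree at most $(m+1)D$, in order of increasing degree. With a power of $D\prod c_i$ as common denominator, the bit size grows by $O((m+1)(\tau+\log D))$ per degree. Then take the determinant.

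(b) In the Jacobian algebra of $g'$ we have $g=c_1w^D+h-\frac1D\sum_{i\ge2}z_i\partial_ih$. Rewriting does not raise the degree in $(w,z_2,\dots,z_m)$. So the matrix is $c_1w^D\,\mathrm{Id}+A$ with $\deg_wA_{\beta\alpha}\le D-1+|\alpha|-|\beta|$. The leading term of its determinant is therefore a power of $c_1w^D$. ∎

Let $\mathcal K$ be the constant sheaf $k$ on $\{g\ne0\}$, extended by zero to $\mathbb C^r\times\mathbb C^m$. Let $p$ be the projection to $\mathbb C^r$, and put
$$\mathcal H_g=R^mp_*\mathcal K.$$

We use a theorem of Broughton [Bro, Thm. 1.2]. If the gradient of a polynomial on $\mathbb C^m$ is bounded away from zero outside a compact set, then each fibre is homotopy equivalent to a bouquet of $(m-1)$-spheres. Their number is the number of critical points off that fibre, counted with multiplicity. Admissible polynomials satisfy the hypothesis.

**Lemma 2.** *(a) $R^qp_*\mathcal K=0$ for $q\ne m$. The formation of $\mathcal H_g$ commutes with restriction to affine subspaces of $\mathbb C^r$. Its stalk at $\theta$ is $H^m(\mathbb C^m,Z_\theta)$, whose dimension is the number of critical points off $Z_\theta$, with multiplicity. It is locally constant of rank $\mu$ where $\Delta_g\neq0$.*

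*(b) For an admissible polynomial $f$ and the family $f-t$, $t\in\mathbb C$, we have $H^*(\mathbb C,\mathcal H_{f-t})=0$.*

*(c) (Unique continuation.) A section of $\mathcal H_g$ over a connected open set is zero if one of its germs is zero.*

*Proof.* (a) The case $m=0$ is immediate. Otherwise let $\theta$ range over a bounded open set $U$. As $R\to\infty$, $R^{-D}g(\theta,Rz)$ tends to $\sum c_iz_i^D$ in $C^1$ on the unit sphere, uniformly in $\theta$. So for all $R\ge R_0$, zero is a regular value of $g(\theta,\cdot)$ on the sphere of radius $R$.

Hence $U\times\{|z|\ge R_0\}$ carries a vector field that fixes $\theta$, is tangent to $\{g=0\}$, and increases $|z|$ at unit speed. Its flow shows that we may replace $\mathbb C^m$ by the closed ball of radius $R_0$. Proper base change now applies, and Broughton's theorem gives the stalks. Ehresmann's theorem gives local constancy.

(b) By (a), $H^q(\mathbb C,\mathcal H_{f-t})=H^{q+m}(\mathbb C\times\mathbb C^m,\operatorname{graph}f)$. Both spaces in this pair are contractible.

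(c) First consider the enlarged family $g-t$ over $\mathbb C^{r+1}$. Its discriminant $\Delta$ has finitely many zeros on each line $\{\theta\}\times\mathbb C$. Let a section over a connected open set $U$ have a zero germ. By local constancy it vanishes on the connected set $U\setminus\{\Delta=0\}$. Its restriction to each line $\{\theta\}\times\mathbb C$ then has finite support, so it extends by zero to the whole line. By (b) it is zero.

A section of $\mathcal H_g$ extends locally to small balls in $\mathbb C^{r+1}$. So the set where its germ vanishes is both open and closed. ∎

Now let $g$ have one parameter $u$, with $m\ge1$. Put $\mathcal F=\mathcal H_g$ and $\mathcal G=\mathcal H_{g'}$. Let $\pi(u,w)=u$, and let $\mathcal G^u$ be the restriction of $\mathcal G$ to the line $\{u\}\times\mathbb C$.

**Lemma 3.** *We have $\mathcal F=R^1\pi_*\mathcal G$. For every $u$, restriction gives an isomorphism $\mathcal F_u\cong H^1(\mathbb C,\mathcal G^u)$, and $H^0(\mathbb C,\mathcal G^u)=0$.*

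*Proof.* The direct image of $\mathcal K$ on the $(u,w)$-plane is $\mathcal G$, placed in degree $m-1$. The Leray spectral sequence therefore gives $\mathcal F=R^1\pi_*\mathcal G$. Compatibly with restriction, it also gives $H^q(\mathbb C,\mathcal G^u)=H^{q+m-1}(\mathbb C^m,Z_u)$. Apply Lemma 2(a). ∎

## 3. Computing the sheaf

### Presentations and braids

A *direction* is a function $\xi(w)=\operatorname{Re}w+\eta\operatorname{Im}w$, with $\eta$ a positive integer. It *separates* a finite set $\Sigma\subset\mathbb C$ if it is injective on $\Sigma$. The *cut* of $\sigma\in\Sigma$ is then the ray $\{\xi(w)=\xi(\sigma),\ \operatorname{Im}w\ge\operatorname{Im}\sigma\}$. The complement of the cuts is simply connected.

Let $\mathcal S$ be a sheaf of $k$-vector spaces on $\mathbb C$ with finite stalks and unique continuation, locally constant off $\Sigma$. It is determined by its *presentation*, which consists of:

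- the space $E$ of sections on the complement of the cuts;
- the maps $T_\sigma\in GL(E)$ of continuation counterclockwise around $\sigma$, that is, across its cut from right to left;
- the subspaces $E_\sigma\subset E$ of sections that extend to a neighbourhood of $\sigma$.

Unique continuation identifies $E_\sigma$ with the stalk at $\sigma$, and $T_\sigma$ fixes it pointwise.

The group $H^1(\mathbb C,\mathcal S)$ classifies $\mathcal S$-torsors. Given a torsor, choose a section on the complement of the cuts as origin. This identifies the set of all such sections with $E$. Those that extend to $\sigma$ form a coset $a_\sigma+E_\sigma$, and continuation around $\sigma$ is the affine map $e\mapsto a_\sigma+T_\sigma(e-a_\sigma)$. Conversely, any choice of cosets defines a torsor, by gluing along the cuts with these maps. A change of origin translates all the $a_\sigma$ by one vector. Thus
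$$H^1(\mathbb C,\mathcal S)=\operatorname{coker}\Big(E\to\bigoplus_{\sigma\in\Sigma}E/E_\sigma\Big).\tag{1}$$
The kernel of the same map is $H^0(\mathbb C,\mathcal S)$.

Let the points of $\Sigma$ move without colliding. The motion extends to a compactly supported isotopy of $\mathbb C$, which carries along $\mathcal S$ and its torsors. Call this *dragging*. Throughout the motion, identify $E$ with the sections on a distant lower half-plane. The result depends only on the braid described by the points.

The data do not change while the $\xi$-order of the points is constant. Suppose $\sigma$ passes above $\rho$, crossing its cut. Put $T=T_\rho$ if it crosses from right to left, and $T=T_\rho^{-1}$ otherwise. The germs at $\sigma$ are continued across the cut of $\rho$, and nothing else is affected. So the only change is
$$T_\sigma\leftarrow TT_\sigma T^{-1},\qquad E_\sigma\leftarrow TE_\sigma,\qquad a_\sigma\leftarrow a_\rho+T(a_\sigma-a_\rho).\tag{2}$$

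### One slice determines the family

Keep the notation of Lemma 3, and assume that $\Delta_g$ is not the zero polynomial. Let $\delta(u,w)$ be the squarefree part of $\Delta_{g'}$. Put
$$\Sigma^u=\{w:\delta(u,w)=0\},\qquad B=\{u:\Delta_g(u)\cdot\operatorname{disc}_w\delta(u)=0\}.$$
The set $B$ is finite. By Lemma 1(b), the points of $\Sigma^u$ vary continuously with $u$ and do not escape to infinity. They do not collide off $B$. For $u$ near any point $u_0$, they form *clusters*, one near each point of $\Sigma^{u_0}$.

We let $u$ range over a large disc, and fix a lower half-plane $\Lambda$ missing all the corresponding sets $\Sigma^u$. The sheaf $\mathcal G$ is constant on the product of the disc and $\Lambda$. This identifies the spaces $E$ of all the sheaves $\mathcal G^u$.

**Lemma 4.** *(a) Let $\xi$ separate $\Sigma^{u_0}$. Let $u$ be sufficiently close to $u_0$, with $\xi$ separating $\Sigma^u$. In the description (1) of $\mathcal F_u$, the image of $\mathcal F_{u_0}$ consists of the classes of those tuples $(a_\sigma)\in E^{\Sigma^u}$ that are constant on each cluster.*

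*(b) Along a path avoiding $B$, the sheaves $\mathcal G^u$ are obtained from one another by dragging, and parallel transport in $\mathcal F$ is dragging of torsors.*

*Proof.* Choose any vectors $a_\rho\in E$, for $\rho\in\Sigma^{u_0}$. They define a $\mathcal G^{u_0}$-torsor with an origin. By Lemma 3 it extends to a $\mathcal G$-torsor on $U\times\mathbb C$, for a small disc $U$ about $u_0$. The origin extends over $U\times\Lambda$.

Choose small discs $N_\rho$ about the points $\rho$, with disjoint images under $\xi$. After shrinking these discs and then $U$, each of the finitely many germs of the torsor at $(u_0,\rho)$ extends over $U\times N_\rho$, and $\Sigma^u\subset\bigcup N_\rho$ for $u\in U$. Each such section can be continued down the strip below $N_\rho$ to $\Lambda$, simultaneously for all $u\in U$. This gives an element of $E$ independent of $u$. Consequently:

$(*)$ The coset attached to $\rho$ over $u_0$ is contained in the coset attached over $u$ to each $\sigma\in\Sigma^u\cap N_\rho$.

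So over $u$ we may take $a_\sigma=a_\rho$ for all $\sigma$ in the cluster of $\rho$. Every element of the finite group $\mathcal F_{u_0}$ arises from some choice of the $a_\rho$. This proves (a).

For (b), let $u_0\notin B$, and choose a direction separating $\Sigma^{u_0}$. The clusters are single points. The maps $T_\sigma$ are constant near $u_0$, because $\mathcal G$ is locally constant off $\{\delta=0\}$. Applied to the trivial torsor, $(*)$ gives $E_\rho\subset E_\sigma$. By Lemma 3 and (1),
$$\sum_{\sigma\in\Sigma^u}\dim E/E_\sigma=\dim E+\dim\mathcal F_u,$$
and the right side is constant off $B$. Hence all the inclusions in $(*)$ are equalities. So the presentation of $\mathcal G^u$, and the coordinates of every local section of $\mathcal F$, are constant near $u_0$. This proves (b) for short paths, and subdivision gives the general case. ∎

Part (a) is what makes a recursion possible: it requires no knowledge of $\mathcal G$ on the special line $u=u_0$.

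**Proposition 5.** *Let $g$ be an admissible family in $m$ variables with one parameter, of total degree at most $D$, with integer coefficients and $\Delta_g\not\equiv0$. Let $\xi$ separate the set $\Sigma$ of roots of $\Delta_g$. If the coefficients of $g$ and $\xi$ have bit size at most $\tau$, then the presentation of $\mathcal H_g$ can be computed in time $(\tau D^{m+1})^{O(1)}$.*

*Proof.* If $m=0$, then $E=k$, $T_\sigma=1$ and $E_\sigma=0$. Let $m\ge1$.

*Step 1: paths.* Compute $\delta$ and $B$. Choose an integer $a\in[0,|B|]$ outside $\xi(B)$, and an integer $R>0$ exceeding $|\operatorname{Im}b|$ for all $b\in B$. For each $\sigma\in\Sigma$, choose rationals $\xi_-<\xi(\sigma)<\xi_+$ such that $[\xi_-,\xi_+]$ contains no other element of $\xi(B)$. Let $\Pi_\sigma$ be the parallelogram $\{\xi_-\le\xi(u)\le\xi_+,\ |\operatorname{Im}u|\le R\}$.

From $a$, go down the line $\xi=a$ to height $-R$, and then horizontally to a lower corner of $\Pi_\sigma$. The path $\alpha_\sigma$ continues straight to $\sigma$. The loop $\ell_\sigma$ instead goes counterclockwise around $\Pi_\sigma$ and returns to $a$ the way it came. These paths avoid $B$, except at the endpoint of $\alpha_\sigma$.

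The required presentation consists of the space $\mathcal F_a$, the monodromies along the $\ell_\sigma$, and the stalks $\mathcal F_\sigma$ transported back along the $\alpha_\sigma$.

*Step 2: one recursive call.* Choose a direction $\xi'$ that separates $\Sigma^u$ for every vertex $u$ of these paths, endpoints included. Each vertex and each pair of points exclude at most one value of the slope $\eta'$. So some $\eta'\le D^{O(m)}$ works.

The sheaf $\mathcal G^a$ belongs to the family $g(a,w,z_2,\dots,z_m)$ with parameter $w$. The discriminant of this family is $\Delta_{g'}(a,w)$, which is nonzero by Lemma 1(b). Compute the presentation of $\mathcal G^a$ in the direction $\xi'$ recursively. Formula (1) then gives $\mathcal F_a$.

*Step 3: braids.* Parametrize a segment of one of the paths as $u(t)$, $0\le t\le1$. For $t<1$ the points $w_i(t)$ of $\Sigma^{u(t)}$ are analytic semi-algebraic functions. The values $\xi'(w_i(0))$ are distinct, so the values $\xi'(w_i(t))$ coincide at only finitely many instants.

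Decompose the space curve $\{(t,w):\delta(u(t),w)=0\}$ cylindrically in the coordinates $(t,\xi'(w),\operatorname{Im}w)$, with adjacencies. An algebraic endpoint $\sigma$ adds only two variables to this computation. We obtain the coincidence instants, the orders of the points before and after each, the order of their imaginary parts at each, and the clusters at the end of $\alpha_\sigma$.

Points with equal $\xi'$ have distinct imaginary parts. A simultaneous crossing can therefore be resolved into transpositions of neighbours, in each of which the higher point passes above the lower. So each path yields a list of $D^{O(m)}$ moves (2).

*Step 4: linear algebra.* By Lemma 4(b), the moves along $\ell_\sigma$ compute its monodromy on $\mathcal F_a$. The moves along $\alpha_\sigma$ compute the transport $\mathcal F_a\to\mathcal F_u$ for all $u$ on $\alpha_\sigma$ close to $\sigma$. Lemma 4(a) gives the subspace $\mathcal F_\sigma\subset\mathcal F_u$, and we pull it back.

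Apart from the recursive call, we used Lemma 1, computations in boundedly many variables, and linear algebra over $k$ in dimension $D^{O(m)}$. The call has one variable fewer, and its bit size is $\tau+O(mD\log D)$. There are $m$ levels, which gives the stated time. ∎

## 4. From the complex fibre to the real one

**Proposition 6.** *Let $D$ be even. Let $f\in\mathbb Z[x_1,\dots,x_n]$ be admissible, with all $c_i>0$, and with $\mu=(D-1)^n$ distinct nonzero complex critical values. Let $R_0,\dots,R_s$ be integer polynomials of degree at most $D$ such that*
$$W=\{x\in\mathbb R^n: f\le0,\ R_0>0,\dots,R_s>0\}$$
*is a union of connected components of $\{f\le0\}$. If all coefficients have bit size at most $\tau$, then all $b_i(W)$ can be computed in time $((s+1)\tau D^n)^{O(1)}$.*

*Proof.* Let $\Sigma$ be the set of critical values, and choose a separating direction with $\eta\le\mu^2$. Compute the presentation of $\mathcal H=\mathcal H_{f-t}$ by Proposition 5. By Lemma 2(a), each $E_\sigma$ is a hyperplane. By Lemma 2(b) and (1), the map $E\to\bigoplus E/E_\sigma$ is an isomorphism.

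*The action of conjugation.* Let $t$ be a rational number outside $\xi(\Sigma)$. Let $c_t$ be the involution of $\mathcal H_t=H^n(\mathbb C^n,f^{-1}(t))$ induced by complex conjugation.

Let $\gamma$ be a path from $t$ to some $\sigma\in\Sigma$ that otherwise avoids $\Sigma$. Transporting $\mathcal H_\sigma$ back along $\gamma$ gives a hyperplane in $\mathcal H_t$. Since $k=\mathbb F_2$, there is a unique linear form $\lambda_\gamma$ with this kernel. We can compute it from the presentation by listing the cuts that $\gamma$ crosses. Conjugation preserves the graph of $f$, so
$$\lambda_{\bar\gamma}=\lambda_\gamma\circ c_t.$$

For each $\sigma$ take the three-segment path $\gamma_\sigma$ that goes down the line $\xi=t$ to below $\Sigma$, then horizontally, then up the line $\xi=\xi(\sigma)$. It crosses no cut, so the forms $\lambda_{\gamma_\sigma}$ are a basis of $\mathcal H_t^*$. Each conjugate path crosses $O(\mu)$ cuts. Computing the forms $\lambda_{\bar\gamma_\sigma}$ therefore gives the matrix of $c_t$.

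*The total Betti number.* The set $M_t=\{x\in\mathbb R^n:f\le t\}$ is a compact manifold with boundary. Let $\beta(t)=\sum_ib_i(M_t)$. We claim that, if $M_t\neq\emptyset$,
$$\beta(t)=\frac{\mu+1}{2}-\operatorname{rank}(1+c_t).\tag{3}$$

Let $\Gamma=\mathbb Z/2$ act by conjugation. The localization theorem [Bre, Ch. VII, §1] says that restriction to the fixed points,
$$H^q_\Gamma(\mathbb C^n,f^{-1}(t))\to H^q_\Gamma(\mathbb R^n,\partial M_t),$$
is an isomorphism in Borel cohomology for large $q$. The complex pair has cohomology only in degree $n$. So the left side is
$$H^{q-n}(\Gamma;\mathcal H_t)=\ker(1+c_t)/\operatorname{im}(1+c_t),$$
of dimension $\mu-2\operatorname{rank}(1+c_t)$. The action on the real pair is trivial, so the right side has the dimension of the total cohomology $H^*(\mathbb R^n,\partial M_t)$. By excision,
$$H^*(\mathbb R^n,\partial M_t)=H^*(M_t,\partial M_t)\oplus H^*(\mathbb R^n,M_t).$$
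The first summand has dimension $\beta(t)$, by Lefschetz duality. The second has dimension $\beta(t)-1$. This proves (3).

Since $M_t$ is empty exactly when $t$ is below the least real critical value, we can compute $\beta$ on every interval of regular real values.

*Individual Betti numbers.* There are $\mu$ distinct critical values, so all critical points are nondegenerate, and real critical values come from real points. When $t$ passes the value of a real critical point of index $i$, one $i$-cell is attached to $M_t$. Either $b_i$ increases by one, or $b_{i-1}$ decreases by one. Call the point *positive* or *negative* accordingly. The jump of $\beta$ tells us which case occurs.

For $t\le0$ the set $M_t\cap W$ is open and closed in $M_t$. Therefore
$$b_i(W)=\#\{\text{positive points of index }i\text{ in }W\}-\#\{\text{negative points of index }i+1\text{ in }W\}.$$

It remains to find the indices and to test membership in $W$. Multiplication by $f$ on the Jacobian algebra has $\mu$ distinct eigenvalues, so $1,f,\dots,f^{\mu-1}$ is a basis. Linear algebra gives polynomials $r_j\in\mathbb Q[t]$ with $x_j=r_j(f)$ at every critical point. We then determine, at the real roots of $\Delta_{f-t}$, the signs of the $R_i$ and of the coefficients of the characteristic polynomial of the Hessian. These are univariate computations, and Descartes' rule gives the index. ∎

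## 5. Proof of Theorem A

We first replace infinitesimals by explicit rational numbers. The notation $1\gg\varepsilon_1\gg\dots\gg\varepsilon_r>0$ means that each number is sufficiently small in terms of the preceding ones.

**Lemma 7.** *Let $Q_0=1-\varepsilon_r|x|^2$, and let $Q_1,\dots,Q_s\in\mathbb Z[\varepsilon_1,\dots,\varepsilon_r,x_1,\dots,x_n]$ have degree at most $d+1$ and bit size at most $\tau$. Let*
$$h(\varepsilon,x)=\min\big(Q_0,\Phi(Q_1,\dots,Q_s)\big),$$
*where $\Phi$ is built from $\min$ and $\max$. One can write down positive rationals $\varepsilon_1^*,\dots,\varepsilon_r^*,\delta^*$ of bit size $\tau d^{O(nr)}$ such that both*
$$\{x:h(\varepsilon^*,x)\ge-\delta^*\}\quad\text{and}\quad\{x:h(\varepsilon^*,x)>-\delta^*\}$$
*have the homology that $\{x:h(\varepsilon,x)\ge0\}$ has for $1\gg\varepsilon_1\gg\dots\gg\varepsilon_r>0$.*

*Proof.* Put $\theta=(\varepsilon,\delta)$, $q_i=Q_i+\delta$ and $h_\theta=h(\varepsilon,\cdot)+\delta$. For a set $I$ of at most $n+1$ indices, call $\theta$ *$I$-critical* if there is an $x$ with $q_i=0$ for all $i\in I$ and $0\in\operatorname{conv}\{\nabla_xQ_i:i\in I\}$.

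For fixed $\varepsilon$, only finitely many $\delta$ are $I$-critical. Indeed, along a smooth path of such pairs $(x,\delta)$ we have $\dot\delta=-\nabla Q_i\cdot\dot x$ for all $i\in I$. A convex combination gives $\dot\delta=0$. So $\delta$ is constant on each of finitely many strata.

The $I$-critical set thus has empty interior. It is defined using one block of $O(n)$ existential quantifiers. By [BPR, Thm. 14.16] it has a quantifier-free description by integer polynomials of degree at most $e=d^{O(n)}$ and bit size $\tau d^{O(nr)}$. Having empty interior, it lies in the union of the zero sets of the nonzero polynomials in this description.

Let $A=2^{\tau d^{O(nr)}}$ bound the sum of the absolute values of the coefficients of each of these polynomials, for all $I$. Consider the connected region
$$\Omega=\{0<\theta_1\le1/(2A),\quad 0<\theta_{j+1}\le\theta_j^{e+1}\ \ (1\le j\le r)\}.$$
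In any one of the polynomials, take the monomial that is lexicographically least when exponents are read from the last variable. On $\Omega$ every other monomial is at most $\theta_1$ times this one. So the polynomial has no zero in $\Omega$, and $\Omega$ contains no critical parameter.

We show that the homology of $\{h_\theta\ge0\}$ is locally constant on $\Omega$. Fix $\theta^0\in\Omega$, and a closed ball containing $\{h_\theta\ge-1\}$ for all $\theta$ near $\theta^0$. By Carathéodory's theorem, at each point $x$ the convex hull of the gradients of all the $q_i(\theta^0,\cdot)$ vanishing at $x$ misses $0$. So some vector is positive on all these gradients.

A partition of unity and compactness give a compactly supported vector field $v$ and a number $\kappa\in(0,1)$ with the following property. For $\theta$ near $\theta^0$, we have $v\cdot\nabla q_i\ge\kappa$ at every point of the ball where $|q_i|\le\kappa$. Thus $h_\theta$ increases along the flow at rate at least $\kappa$ while $|h_\theta|\le\kappa$. Hence all inclusions among the sets $\{h_\theta\ge a\}$ and $\{h_\theta>a\}$ with $|a|<\kappa$ are homotopy equivalences.

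For $\theta$ close to $\theta^0$ we have
$$\{h_{\theta^0}\ge\kappa/4\}\subset\{h_\theta\ge0\}\subset\{h_{\theta^0}\ge-\kappa/4\}\subset\{h_\theta\ge-\kappa/2\}.$$
Both composites of two consecutive inclusions are equivalences. So the middle inclusion is a homology isomorphism, which proves local constancy.

The sets $\{h_\theta\ge0\}$ and $\{h_\theta>0\}$ therefore have one and the same homology throughout $\Omega$. For fixed $\varepsilon$ and small $\delta>0$, the compact set $\{h\ge-\delta\}$ deformation retracts onto $\{h\ge0\}$, by triangulation of semi-algebraic functions. Take for $(\varepsilon^*,\delta^*)$ the point of $\Omega$ at which all the upper bounds are attained. ∎

### Proof of Theorem A(a)

To remove strict inequalities, add a variable $y$ and the equation $y\prod P_j=1$, where the product is over the strict conditions, and make those conditions weak. This does not change the homeomorphism type, and it preserves the form of the claimed bound. An equation is a pair of weak inequalities. So we may assume $S=\{P_1\ge0,\dots,P_s\ge0\}$.

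The set $S$ is homotopy equivalent to its intersection with any sufficiently large ball. Lemma 7 with $r=1$ therefore gives a bounded open set
$$U=\{R_0>0,\dots,R_s>0\}$$
with the homology of $S$. The $R_i$ are integer polynomials of degree at most $d$ and bit size $\tau d^{O(n)}$.

Let $F=\prod R_i$, and let $D$ be the least even integer greater than $(s+1)d$. Put
$$G=\sum_{i=1}^nD^i(x_i^D-Dx_i+D),\qquad f_\nu=G-\nu F.$$
Then $G>0$ on $\mathbb R^n$, and $f_\nu$ is admissible.

The critical values of $G$ are $\sum_iD^i(D-(D-1)\zeta_i)$, where $\zeta_i^{D-1}=1$. They have positive real part. They are distinct: if $j$ is the last index with $\zeta_j\neq\zeta_j'$, then
$$D^j|\zeta_j-\zeta_j'|\ge\frac{4D^j}{D-1}>2\sum_{i<j}D^i.$$

Compute $\chi(\nu,t)=\Delta_{f_\nu-t}$ by Lemma 1. The polynomial $\chi(\nu,0)\cdot\operatorname{disc}_t\chi(\nu,t)$ is nonzero at $\nu=0$. Fix a positive integer $\nu$ larger than all its real roots. By Cauchy's bound, bit size $\tau^{O(1)}(sd)^{O(n)}$ suffices. Then $f=f_\nu$ has $\mu$ distinct nonzero critical values.

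Put
$$W=U\cap\{f\le0\}=\{x\in U:F/G\ge1/\nu\}.$$
On $\partial U$ we have $F=0$, so $f=G>0$ there. Hence $W$ is a union of components of $\{f\le0\}$.

The function $F/G:U\to(0,\infty)$ is proper. It has no critical value $1/\nu'$ with $\nu'\ge\nu$, because that would give $\chi(\nu',0)=0$. So $U$ deformation retracts onto $W$. Proposition 6 now computes $b_i(W)=b_i(S)$ within the claimed time. ∎

### Proof of Theorem A(b)

List the $(sd)^{O(n)}$ realizable sign conditions on the $P_i$ [BPR, Ch. 13], and keep those that satisfy the formula. If there are none, $S$ is empty. For a retained sign condition $\omega$, let $S_\omega(\alpha,\beta)$ be defined by $\alpha|x|^2\le1$ together with
$$P_i\ge\alpha\ \text{ if }\omega_i=+,\qquad P_i\le-\alpha\ \text{ if }\omega_i=-,\qquad |P_i|\le\beta\ \text{ if }\omega_i=0.$$
Gabrielov and Vorobjov [GV, Lemma 1.9 and Thm. 1.10] prove that, for $1\gg\alpha_n\gg\beta_n\gg\dots\gg\alpha_0\gg\beta_0>0$, the union of all the sets $S_\omega(\alpha_l,\beta_l)$ is homotopy equivalent to $S$.

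Apply Lemma 7 with $r=2n+2$. We obtain a compact set $K=K_1\cup\dots\cup K_M$ with the homology of $S$, where $M=(sd)^{O(n)}$. Here $K_j=\{x:q(x)\ge0\text{ for all }q\in\mathcal Q_j\}$, and $\mathcal Q_j$ consists of $O(s)$ integer polynomials of degree at most $d$ and bit size $\tau d^{O(n^2)}$.

We remove the union by a fibred join, as in Basu–Zell [BZ]. Let $J$ be the compact set of points $(x,t_0,\dots,t_{n+1},y_0,\dots,y_{n+1})$ such that, for all $l$, $j$ and $q\in\mathcal Q_j$,
$$t_l\ge0,\qquad\sum t_l=1,\qquad1\le y_l\le M,$$
$$t_l\prod_{i=1}^M(y_l-i)=0,\qquad t_l\,q(x)\prod_{i\ne j}(y_l-i)^2\ge0.$$
The second line says that $y_l\in A(x):=\{j:x\in K_j\}$ whenever $t_l>0$.

So $J$ projects onto $K$. The fibre over $x$ maps onto the join of $n+2$ copies of the finite set $A(x)$, with cubes as fibres. This join is $n$-connected. The Vietoris–Begle theorem, applied to both maps, gives $b_i(J)=b_i(K)$ for $i\le n$.

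The set $J\subset\mathbb R^{3n+4}$ is defined by a conjunction of $(sd)^{O(n)}$ conditions of degree $(sd)^{O(n)}$. Part (a) computes its Betti numbers in time $\tau^{O(1)}(sd)^{O(n^2)}$. ∎

## 6. Proof of Theorem B

This section is independent of the preceding ones.

### Step 1: a short formula with many solutions

Let $I=[-1,1]$, $\varphi_0(x)=2x^2-1$ and $\varphi_j=\varphi_{j-1}\circ\varphi_{j-1}$. Each $\varphi_j$ maps $I$ to itself. The polynomial $\varphi_n$ is the Chebyshev polynomial of degree $2^{2^n}$, so it has $2^{2^n}$ roots in $(-1,1)$.

Put $m=4n+2$ and $x=x_n$, and name the other variables
$$(v_1,\dots,v_m)=(x_0,y_0,b_1,z_1,\ \dots,\ x_{n-1},y_{n-1},b_n,z_n,\ y_n,q).$$
For $a\in I$, define $S_0\subset I^m\times I$ by the equations
$$y_0=\varphi_0(x_0),\qquad y_n=0,\qquad x-a=2q^2,$$
and, for $1\le j\le n$,
$$b_j^2=b_j,\qquad x_{j-1}=x_j+b_j(z_j-x_j),\qquad y_{j-1}=z_j+b_j(y_j-z_j).$$

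Let $\pi$ forget the first coordinate. Define $S_i\subset I^{m-i}\times I$ by $S_i=\pi(S_{i-1})$, unless $v_i$ is one of the $b_j$. In that case put
$$S_i=\pi(S_{i-1}\cap\{v_i=0\})\cap\pi(S_{i-1}\cap\{v_i\ne0\}).$$
Every set being projected is compact, since $b_j\ne0$ means $b_j=1$.

By induction, $S_{4j}$ is defined by $y_j=\varphi_j(x_j)$ together with the original equations that involve only the remaining variables. Indeed, eliminating $x_{j-1},y_{j-1}$ leaves the condition $z_j=\varphi_{j-1}(x_j)$ when $b_j=0$, and $y_j=\varphi_{j-1}(z_j)$ when $b_j=1$. The next step imposes both conditions, and the step after it eliminates $z_j$. Hence
$$S_m=\{x\in I:\varphi_n(x)=0,\ x\ge a\}.$$
As $a$ goes from $-1$ to $1$, the cardinality of $S_m$ takes every value from $2^{2^n}$ down to $0$.

### Step 2: closure simulates projection

Let
$$Q=\{(w_1,t_1,\dots,w_m,t_m,x):|w_l|\le|t_l|\le1,\ |x|\le1\}.$$
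Let $Y_i\subset Q$ be the set where $t_l=0$ for $l\le i$ and $t_l\ne0$ for $l>i$. For $C\subset I^{m-i}\times I$, put
$$C^\sharp=\{\text{points of }Y_i\text{ with }(w_{i+1}/t_{i+1},\dots,w_m/t_m,x)\in C\}.$$
If $C\subset I^{m-i+1}\times I$ is compact, then
$$\overline{C^\sharp}\cap Y_i=(\pi C)^\sharp.\tag{4}$$
For the inclusion $\supset$, put $w_i=t_iv_i$ and let $t_i\to0$. For $\subset$, pass to a subsequence along which the bounded ratio $w_i/t_i$ converges.

Substitute $v_l=w_l/t_l$ in the equations of $S_0$ and clear denominators. We get $O(n)$ equations, each of bounded degree and with boundedly many terms. They define a closed set $A_0\subset Q$ with $A_0\cap Y_0=S_0^\sharp$. Let $A_1,\dots,A_{2m}$ be the subsets $\{w_l=0\}$ and $\{t_l=0\}$ of $Q$.

The operation $\sharp$ commutes with intersection, and turns the condition $v_i=0$ into $w_i=0$. With (4), this proves:

$(**)$ The set $S_m^\sharp$ is obtained from $A_0,\dots,A_{2m}$ by a sequence of intersections, differences and closures that does not depend on $a$.

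### Step 3: making the sets $A_i$ topologically visible

Let $Z$ be the compact algebraic set
$$w_l^2+w_l'^2=t_l^2,\qquad t_l^2+t_l'^2=1\quad(1\le l\le m),\qquad x^2+x'^2=1.$$
The map $p:Z\to Q$ that forgets the primed variables is the quotient by their sign changes. It is therefore open, so $p^{-1}$ commutes with closure.

Put $N=2m+1$ and $A_N=Q$. The set $Z$ is a product of $m$ surfaces and a circle. For $1\le i\le N$, the local dimension of $p^{-1}(A_i)$ is everywhere $N-2$, $N-1$ or $N$.

Put $e_i=3i$ for $1\le i\le N$, and $e_0=4N+1$. In $\mathbb R^{4N+2}$ consider the spheres
$$C_i=\{c:|c|^2=(i+1)c_1,\ \ c_l=0\text{ for }l>e_i+1\}.$$
The sphere $C_i$ has dimension $e_i$, and any two of these spheres meet only at $0$. Define
$$X^i=p^{-1}(A_i)\times C_i,\qquad X_a=\bigcup_{i=0}^NX^i.$$

The compact set $X_a$ is the zero set of a polynomial that can be evaluated with $O(n)$ arithmetic operations. To see this, use sums of squares for intersections and a product for the union, impose the equations of $Z$ once, and compute the tail sums $\sum_{l>j}c_l^2$ cumulatively. Now introduce one variable and one equation for each operation, and set the output to zero. This gives $O(n)$ equations of degree at most two, whose solution set is homeomorphic to $X_a$.

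The sets $p^{-1}(A_i)\times(C_i\setminus\{0\})$ are open in $X_a$ and dense in $X^i$. Their local dimensions lie in the pairwise disjoint ranges
$$J_i=[N-2+3i,\ N+3i]\quad(1\le i\le N),\qquad J_0=[4N+1,\infty).$$
Manifold points are dense in any semi-algebraic set. Hence $X^i$ is the closure of the set of points of $X_a$ that have a neighbourhood homeomorphic to $\mathbb R^j$ for some $j\in J_i$.

It follows that every homeomorphism $X_a\to X_{a'}$ respects each $X^i$. It therefore respects each set $X^i\cap X^N=p^{-1}(A_i)\times\{0\}$, for $i<N$. By $(**)$, it maps the finite set
$$F_a=p^{-1}(S_m^\sharp)\times\{0\}$$
onto $F_{a'}$. So $|F_a|=2^{m+1}|S_m|$ is the same for homeomorphic members of the family. It takes $2^{2^n}+1$ values, which proves (a).

Every self-homeomorphism of $X_{-1}$ preserves the finite set $F_{-1}$. But a point in the interior of a simplex of positive dimension has an infinite orbit under self-homeomorphisms of the complex. So does a point on a Whitney stratum of positive dimension, by Thom–Mather local triviality. Hence every point of $F_{-1}$ is a vertex of every triangulation, and is itself a stratum in every Whitney stratification with connected strata. This proves (b). ∎
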